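# Entropy and repelling cycles of arbitrary non-archimedean rational maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bajpai, Benedetto, Chen, Kim, Marschall, Onul and Xiao computed the entropies of a rational map on the Berkovich line whose Julia set is connected, has finite hyperbolic diameter, and carries a suitable Markov partition. We prove formulas for both entropies without any of these hypotheses. This answers a question of Favre and Rivera-Letelier. We show that the topological entropy need not be the logarithm of an algebraic integer, and that over suitable fields it takes every real value $\ge\log 2$. Finally, we prove that the finite-diameter hypothesis holds exactly when there is no repelling classical cycle. This implies Hsia's repelling density conjecture in characteristic zero.

## 1. Introduction

Let $K$ be an algebraically closed field of any characteristic, complete for a nontrivial non-archimedean absolute value. Let $\mathsf P$ be the Berkovich projective line over $K$. The points of $\mathbb P^1(K)$ are called *classical*, and $\mathbb H=\mathsf P\setminus\mathbb P^1(K)$ carries the hyperbolic metric $d_{\mathbb H}$. Throughout, $f\in K(z)$ has degree $d\ge2$, Julia set $J\subset\mathsf P$, equilibrium measure $\rho$, and local degrees $\deg_x f$.

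### Previous results

Favre and Rivera-Letelier [FR1] proved that
$$\int\log\frac d{\deg_xf}\,d\rho(x)\le h_\rho(f)\le h_{\rm top}(f)\le\log d .$$
They asked whether the first inequality is always an equality [FR1, Question 2]. The difficulty is wild ramification: $f$ can fail to be locally injective at uncountably many points of $J$.

Theorem B of Bajpai et al. [B+] gives equality under three hypotheses:

- $J$ is connected;
- $J$ has finite hyperbolic diameter;
- $J$ has a countable Markov partition into connected sets on which $f$ is injective, satisfying an expansion condition.

That theorem also expresses $h_{\rm top}(f)$ as a Gurevich entropy. It yields an example in which $e^{h_{\rm top}}$ is a cubic algebraic integer.

Equality is also known when $\rho(\mathbb H)=0$ [FR1]. For tame maps it follows from the classification in [FR2], which shows moreover that $e^{h_{\rm top}}$ is then an integer. In the related setting of subhyperbolic maps acting on the points of a discretely valued field, with compact Julia set, $e^{h_{\rm top}}$ is a weak Perron number [HNW]. To my knowledge, no formula for either entropy was known for general wild maps.

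Hsia [Hs] conjectured that repelling classical periodic points are dense in $J\cap\mathbb P^1(K)$. In characteristic zero, Bézivin proved this provided that at least one such point exists ([Bé, Théorème 3]; see [Ok, §4] for general $K$). The conjecture is known for maps with positive Lyapunov exponent [Ok], and it follows from [FR2] for tame maps. Recently, Truong [Tr] treated cubic maps, and Fan, Nie and Wang [FNW] proved it for all maps with coefficients algebraic over $\mathbb Q_p$.

### New results

An invariant Borel probability measure $\nu$ on $J$ disintegrates as $\nu=\int\nu_y\,d\nu(y)$, where $\nu_y$ is a probability on the finite set $f^{-1}(y)$. Write $H(\nu_y)$ for its Shannon entropy.

**Theorem 1.** *For every $f$ and every invariant Borel probability measure $\nu$ on $J$,*
$$h_\nu(f)=\int H(\nu_y)\,d\nu(y).$$
*In particular, $h_\rho(f)=\int\log(d/\deg_xf)\,d\rho(x)$ for every $f$.*

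Call $a\in\mathsf P$ *separating* if at least two components of $\mathsf P\setminus\{a\}$ meet $J$. Such points are of type II or III. They exist unless $J$ is a single point, in which case $h_{\rm top}(f)=0$. Let $N_n(y)=\#f^{-n}(y)$, counted **without** multiplicity.

**Theorem 2.** *For every $f$ and every separating point $a$,*
$$h_{\rm top}(f)=\lim_{n\to\infty}\frac1n\log N_n(a),\qquad N_n(a)=O\big(e^{nh_{\rm top}(f)}\big).$$
*Moreover, $h_{\rm top}(f)$ is the supremum of $\frac1m\log M$ over all $m,M\ge 1$ such that some closed disc $E$ contains $M$ components of $f^{-m}(E)$.*

**Theorem 3.** *Suppose $K$ has residue characteristic $p>0$.*

*(a) Let $\pi\in K$ satisfy $|p|<|\pi|^{3p+3}<1$. The polynomial*
$$f(z)=\pi^{-3p}z^p(z^p-1)+\pi^{-2}z^p(z-1)+\pi^3z$$
*has $e^{h_{\rm top}(f)}=5p/108^{1/5}$, which is not an algebraic integer.*

*(b) If $|K^\times|=\mathbb R_{>0}$, the set of topological entropies of polynomials of degree $\ge 2$ over $K$ is exactly $\{0\}\cup[\log2,\infty)$. Every such value is attained with $J$ of finite hyperbolic diameter.*

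Part (a) applies over $\mathbb C_p$ with $\pi$ an algebraic number.

**Theorem 4.** *For every $f$, the following are equivalent:*

1. *$J$ is contained in $\mathbb H$ and has finite hyperbolic diameter;*
2. *$J$ contains no classical point;*
3. *$f$ has no repelling classical periodic point.*

*Consequently, if $\operatorname{char}K=0$, the repelling classical periodic points are dense in $J\cap\mathbb P^1(K)$.*

The last assertion needs characteristic zero. In characteristic $p$, take $f(z)=cz(1+z)^p$ with $|c|>1$. Then $zf'(z)=f(z)$, so every cycle in $K^\times$ has multiplier $1$. Thus $0$ is the only repelling classical periodic point, although $-1\in J$.

**Sources of ideas.** The integral in Theorem 1 is Ruelle's folding entropy [Ru]. Theorem 2 is an analogue of the Misiurewicz–Szlenk theory of interval maps [MS], and its counting argument is related to Kato's bounds on regular curves [Ka]. Lemma 6.1 is the standard inverse-branch argument of Pesin theory, as used in [FR2]. The function in Lemma 6.2 is a sub-action in the sense of ergodic optimization, obtained here from compactness of subharmonic functions.

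## 2. Preliminaries

We use the following standard facts. See [BR], [FR1], and the summary in [B+, §§1–2].

**(S1)** The space $\mathsf P$ is compact, Hausdorff, locally connected and uniquely arcwise connected. A subset is connected if and only if it contains the arc $[x,y]$ between any two of its points. Hence intersections of connected sets are connected. A *direction at $x$* is a component of $\mathsf P\setminus\{x\}$. It is open, has boundary $\{x\}$, and has connected complement.

**(S2)** The map $f$ is continuous and open, preserves types, and satisfies $\sum_{f(x)=y}\deg_xf=d$.

**(S3)** The set $J$ is compact, metrizable and totally invariant. It is the support of $\rho$, and $f^*\rho=d\rho$. Also $h_{\rm top}(f)=h_{\rm top}(f|_J)$. If $J$ is a single point, that point lies in $\mathbb H$. A classical periodic point lies in $J$ if and only if it is repelling.

**(S4)** If an open set $U$ meets $J$, then $J\subset f^k(U)$ for some $k$, and $U$ meets the backward orbit of every point of $\mathbb H$.

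**Lemma 2.1.** *If $C\subset\mathsf P$ is connected, every component of $f^{-1}(C)$ maps onto $C$. In particular, there are at most $d$ components.*

*Proof.* By (S1), it suffices to treat a compact arc $C$. The map $f^{-1}(C)\to C$ is open and closed, so every nonempty clopen subset maps onto $C$. There are therefore at most $d$ disjoint nonempty clopen subsets. Hence the components are clopen and map onto $C$. ∎

**Lemma 2.2.** *Let $D$ be a direction at $f(x)$. There is a component $V$ of $f^{-1}(D)$ such that $(x,x']\subset V$ for all $x'\in V$. Consequently, preimages of separating points are separating.*

*Proof.* Since $f$ is open, $x$ lies in the closure of $f^{-1}(D)$, and hence in the closure of one of its finitely many components $V$. Then $V\cup\{x\}$ is connected, which proves the first claim.

Two different directions at $f(x)$ give disjoint sets $V$, which must lie in different directions at $x$. If $D$ meets $J$, so does $V$, by Lemma 2.1. ∎

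We write $|\alpha|$ for the number of nonempty atoms of a partition $\alpha$, and $\alpha(x)$ for the atom containing $x$.

**Lemma 2.3.** *Let $\alpha,\alpha^1,\dots,\alpha^m$ be finite partitions of $\mathsf P$ into connected sets.*

*(a) Let $G\subset\mathsf P$ be a finite tree, with a finite vertex set containing its ends and branch points. At most $|\alpha|-1$ edges of $G$ have their endpoints in different atoms of $\alpha$.*

*(b) We have $|\alpha^1\vee\dots\vee\alpha^m|\le\sum_i|\alpha^i|$.*

*Proof.* (a) Deleting these edges leaves exactly one component for each atom that contains a vertex.

(b) Choose a point in each atom of the join. Let $G$ be the tree they span, with these points among its vertices. Delete the edges counted in (a) for each $\alpha^i$. At most $1+\sum_i(|\alpha^i|-1)$ components remain, and the vertices of each lie in a single atom of the join. ∎

Suppose $J$ has more than one point. Choose a dense sequence $(z_i)$ in $J$. Let $Y$ be the union of countable dense subsets of the open arcs $(z_i,z_j)$. Every point of $Y$ is separating, and
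$$Y\cap(x,x')\text{ is infinite whenever }x\ne x'\text{ lie in }J.\tag{2.1}$$
Indeed, since directions are open, every compact subarc of $(x,x')$ lies in some $(z_i,z_j)$. Note also that only countably many directions at any given point meet $J$.

## 3. Proof of Theorem 1

We may assume that $J$ has more than one point. All entropies in this section are taken with respect to $\nu$. For their basic properties, see [Wa].

A *cell partition* is a finite partition of $\mathsf P$ into connected sets with finite boundary. Such sets are Borel, and joins of cell partitions are cell partitions. Given a cell partition $\alpha$, let $f^\#\alpha$ consist of the components of the sets $f^{-1}(A)$, $A\in\alpha$. This is again a cell partition, and it refines $f^{-1}\alpha$.

**Lemma 3.1.** *Let $\alpha$ be a cell partition. Put $\alpha_1=\alpha$ and $\alpha_{n+1}=\alpha\vee f^\#\alpha_n$. Then*
$$h_\nu(f,\alpha)\le\limsup_{n\to\infty}H(f^\#\alpha_n\mid f^{-1}\alpha_n).$$

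*Proof.* By induction, the partitions $\alpha_n$ increase, and $\alpha_n$ refines $\bigvee_{i<n}f^{-i}\alpha$. Invariance of $\nu$ gives
$$H(\alpha_{n+1})-H(\alpha_n)=H(f^\#\alpha_n\mid f^{-1}\alpha_n)+H(\alpha\mid f^\#\alpha_n).$$
It suffices to show that the last term tends to $0$.

Put $C(x)=\bigcap_n\alpha_n(x)$. Then $C(x)\subset f^{-1}C(fx)$. So the bounded Borel function $m(x)=\nu(C(x))$ satisfies $m\le m\circ f$. By invariance, equality holds almost everywhere. Thus
$$\nu\big(f^{-1}C(fx)\setminus C(x)\big)=0\quad\text{for $\nu$-almost every }x.\tag{3.1}$$

Let $S$ be the finite set of boundary points of atoms of $\alpha$. An atom of $f^\#\alpha_n$ that misses $S$ is connected, so it lies in one atom of $\alpha$. It contributes nothing to $H(\alpha\mid f^\#\alpha_n)$.

Fix $s\in S$. The atoms $A_n=(f^\#\alpha_n)(s)$ decrease to a set $A$.

If $\nu(A)=0$, the contribution of $A_n$ is at most $\nu(A_n)\log|\alpha|$, which tends to $0$.

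If $\nu(A)>0$, choose $x\in A$ satisfying (3.1). We have $A\subset f^{-1}C(fx)$ and $C(x)\subset\alpha(x)$, so $\nu(A_n\setminus\alpha(x))\to0$. Again the contribution of $A_n$ tends to $0$. ∎

Enumerate as $D_1,D_2,\dots$ the directions at points of $Y\cup f(Y)$ that meet $J$. Define cell partitions
$$\beta_k=\bigvee_{i\le k}\{D_i,\mathsf P\setminus D_i\}.$$
By (2.1), they separate the points of $J$, so they generate its Borel $\sigma$-algebra $\mathcal B$. Hence $h_\nu(f)=\lim_k h_\nu(f,\beta_k)$.

Put $F=\int H(\nu_y)\,d\nu(y)$. For every finite Borel partition $\alpha$,
$$H(\alpha\mid f^{-1}\mathcal B)=\int H_{\nu_y}(\alpha)\,d\nu(y)\le F.\tag{3.2}$$
For $\alpha=\beta_k$, the left side increases to $F$. Since $h_\nu(f,\beta_k)\ge H(\beta_k\mid f^{-1}\mathcal B)$, we get $h_\nu(f)\ge F$.

For the reverse inequality, let $G_j$ be the set of $x\in J$ such that $(f^\#\beta_j)(x)$ contains another preimage of $f(x)$. It is the projection of a Borel subset of $J\times J$, and hence is $\nu$-measurable.

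The sets $G_j$ decrease to the empty set. Indeed, let $x\neq x'$ in $J$ have the same image $y$. By (2.1), there is $w\in Y\cap(x,x')$ with $f(w)\ne y$. The direction at $f(w)$ containing $y$ is one of the $D_i$, so $f(w)\notin\beta_j(y)$ for large $j$. Then $x$ and $x'$ lie in different components of $f^{-1}(\beta_j(y))$.

Now let $k\ge j$, and let $\gamma$ be any cell partition refining $\beta_k$. By Lemma 2.1, an atom of $f^\#\beta_j\vee f^{-1}\gamma$ is a union of at most $d$ atoms of $f^\#\gamma$, all mapping onto the same atom of $\gamma$. If there are at least two of them, all their Julia points belong to $G_j$. Therefore
$$\begin{aligned}H(f^\#\gamma\mid f^{-1}\gamma)&\le H(f^\#\beta_j\mid f^{-1}\gamma)+H(f^\#\gamma\mid f^\#\beta_j\vee f^{-1}\gamma)\\&\le H(f^\#\beta_j\mid f^{-1}\beta_k)+\nu(G_j)\log d.\end{aligned}$$
By Lemma 3.1 with $\alpha=\beta_k$, the last expression bounds $h_\nu(f,\beta_k)$. Letting $k\to\infty$ and using (3.2) gives
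$$h_\nu(f)\le F+\nu(G_j)\log d.$$
Letting $j\to\infty$ proves $h_\nu(f)=F$.

Finally, $f^*\rho=d\rho$ says that $\rho_y=\frac1d\sum_{f(x)=y}(\deg_xf)\,\delta_x$. This gives the formula for $h_\rho(f)$. ∎

## 4. Proof of Theorem 2

Write $h=h_{\rm top}(f)$. Since $f$ is surjective, $N_n(a)$ is nondecreasing in $n$.

**Upper bound for $h$.** Let $\beta$ be a join of $r$ partitions $\{D,\mathsf P\setminus D\}$, where each $D$ is a direction at a point of $Y$ and meets $J$. Both $D$ and $\mathsf P\setminus D$ contain open sets meeting $J$. By (S4), there is $k$ such that each of these $2r$ sets meets $\bigcup_{l\le k}f^{-l}(a)$.

By Lemma 2.1, for $i<n$ the preimage of each such set under $f^i$ has at most $N_{n+k}(a)$ components. Lemma 2.3(b) then gives
$$\Big|\bigvee_{i<n}f^{-i}\beta\Big|\le 2rn\,N_{n+k}(a).$$
By (2.1), an increasing sequence of such partitions $\beta$ generates the Borel $\sigma$-algebra of $J$. The variational principle yields
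$$h\le\liminf_{n\to\infty}\frac1n\log N_n(a).\tag{4.1}$$

**Horseshoes.** Suppose a closed disc $E$ contains $M$ components of $f^{-m}(E)$. They are disjoint and compact, and each maps onto $E$. The set of points whose $f^m$-orbit stays in their union therefore factors onto the full shift on $M$ symbols. Hence
$$M\le e^{mh}.\tag{4.2}$$

**Lower bound for $h$.** Choose two directions $D^+,D^-$ at $a$ meeting $J$. Choose $z^\pm\in D^\pm\cap J$ and $b^\pm\in(a,z^\pm)$. Let $E^\pm$ be the complement of the direction at $b^\pm$ containing $a$. This is a closed disc in $D^\pm$, with boundary $\{b^\pm\}$, whose interior meets $J$. By (S4), fix $k$ such that $J\subset f^k(E^\pm)$ for both signs.

Let $\alpha$ be the partition into components of $f^{-n}(D^+)$ and of $f^{-n}(\mathsf P\setminus D^+)$. For each $x\in f^{-n}(a)$, Lemma 2.2 applied to $f^n$ gives $x'\ne x$ with $(x,x']\subset f^{-n}(D^+)$. Consider the tree spanned by all the points $x,x'$, with these among its vertices.

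The first edge from $x$ towards $x'$ has exactly one endpoint outside $f^{-n}(D^+)$, namely $x$. These edges are therefore distinct, and each joins different atoms of $\alpha$. By Lemma 2.3(a),
$$N_n(a)\le|\alpha|-1.$$

Each atom of $\alpha$ contains a component of $f^{-n}(E^+)$ or of $f^{-n}(E^-)$. So for one $E\in\{E^+,E^-\}$, the set $f^{-n}(E)$ has at least $N_n(a)/2$ components $W$.

Each $W$ meets $J$, so some component $W'$ of $f^{-k}(W)$ meets $E$. The sets $W'$ are disjoint and connected. At most one contains the boundary point of $E$, and all the others lie in $E$. Thus $E$ contains at least $N_n(a)/2-1$ components of $f^{-(n+k)}(E)$. By (4.2),
$$N_n(a)\le2e^{(n+k)h}+2.$$
Together with (4.1), this estimate and the horseshoes just constructed prove all the assertions. ∎

## 5. Proof of Theorem 3

Write $v=-\log|\cdot|$. Let $E$ be the closed unit disc, and let $\zeta$ be its boundary, the Gauss point. The point associated with a disc of radius $e^{-t}$ in $E$ is said to have *depth* $t$. All points counted in this section are of type II.

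For a polynomial $g$, write
$$g(c+z)-g(c)=\sum_{j\ge1}g_jz^j.$$
The point of depth $u$ centred at $c$ maps to a point of radius $\exp(-\min_j(v(g_j)+ju))$. Its local degree is the largest minimizing $j$. Since local degrees add up to the degree, we obtain the following rule.

**Lemma 5.1.** *Suppose $g$ maps a closed disc $B\subset E$ of radius $e^{-u_0}$ onto $E$ with degree $q\ge2$. Suppose that $v(g_1)=v_1$ and $v(g_q)=v_q$ for all classical $c\in B$, and that for all such $c$,*
$$v(g_j)+ju>\min(v_1+u,\;v_q+qu)\qquad(u\ge u_0,\ j\ne1,q).$$
*Then the preimages in $B$ of a point of depth $t$ have depth*
$$\max\big(t-v_1,\;(t-v_q)/q\big).$$
*There are $q$ of them if $t-v_1>(t-v_q)/q$, and one otherwise.*

In each example below, $f^{-1}(E)$ is the union of two closed discs $B_0,B_1$, lying in the residue classes of $0$ and $1$. By (S4), $J\subset E$. Hence $J$ meets both discs, and $\zeta$ is separating.

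### Part (a)

In this part, rescale valuations and depths so that $v(\pi)=1$. Let $B_i=\{v(z-i)\ge3\}$ for $i=0,1$. Since $v(p)>3p+3$, for $|c|\le 1$ we have
$$f(c+z)-f(c)\equiv(\pi^{-2}c^p+\pi^3)z+\big(\pi^{-3p}(2c^p-1)+\pi^{-2}(c-1)\big)z^p+\pi^{-2}z^{p+1}+\pi^{-3p}z^{2p}$$
modulo coefficients of valuation greater than $3$.

Also $f(0)=0$ and $f(1)=\pi^3$. It follows that each $B_i$ maps onto $E$ with degree $p$, so $f^{-1}(E)=B_0\cup B_1$. Lemma 5.1 applies with $q=p$ and $v_p=-3p$. We have $v_1=3$ on $B_0$, and $v_1=-2$ on $B_1$.

Put $\delta_0=-3$ and $\delta_1=2$. In $B_i$, a point of depth $t$ therefore has:

- $p$ preimages of depth $t+\delta_i$, if $t+\delta_i>t/p+3$;
- one preimage of depth $t/p+3$, otherwise.

Define $s>0$ by $e^{5s}=3/2$, and put
$$\lambda=p(e^{2s}+e^{-3s})=5p/108^{1/5}.$$
Give a point of depth $t$ the weight $e^{st}\ge 1$. Since $e^{6s}<2\le p$, we have $e^{s(t/p+3)}\le pe^{s(t+\delta_i)}$. Thus the total weight of the preimages of a point is at most $\lambda$ times its own weight. Hence $N_n(\zeta)\le\lambda^n$.

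Conversely, pulling $\zeta$ back repeatedly through $B_1$ gives a point $y$ of depth greater than $12$. At such depths, the first alternative holds for both values of $i$.

Consider words with $2k$ zeros and $3k$ ones. The corresponding increments $\delta_i$ sum to zero, so some cyclic rotation of each word has all partial sums nonnegative. Each word with this property contributes $p^{5k}$ preimages of $y$. Thus
$$N_{5k}(y)\ge\frac{p^{5k}}{5k}\binom{5k}{2k}=\lambda^{5k+o(k)}.$$
Theorem 2 gives $h_{\rm top}(f)=\log\lambda$. Finally, $\lambda^5=3125p^5/108$ is rational and is not an integer for any prime $p$. So $\lambda$ is not an algebraic integer. ∎

### Part (b)

**There are no values in $(0,\log2)$.** Let $f$ be a polynomial whose Julia set has more than one point. Let $E'$ be the smallest closed disc of the affine line containing $J$.

The components of $f^{-1}(E')$ are closed discs meeting $J$. None strictly contains $E'$, since otherwise $f(E')$ would be a smaller disc containing $J$. So all of them lie in $E'$. If there were only one, it would contain $J$ and equal $E'$. Its boundary point would be totally invariant, and (S4) would force $J$ to be that point. So there are at least two, and (4.2) gives $h_{\rm top}(f)\ge\log2$.

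**A family of examples.** Let $q>1$ be a power of $p$. Fix $L>0$ with $|p|<e^{-2L}$, and $A\in K$ with $|A|=e^L$. For $0<w<L/q$, choose $b\in K$ with $|b|=e^w$, and set
$$g(z)=Az^q(z-1)+bz,\qquad f(z)=g(z)^q .$$

On $B_0=\{v(z)\ge L/q\}$, the Taylor coefficients of $g$ satisfy
$$v(g_1)=-w,\qquad v(g_q)=v(g_{q+1})=-L,\qquad v(g_j)>0\quad(1<j<q).$$
The last inequality holds because the relevant binomial coefficients are divisible by $p$. So $g$ maps $B_0$ onto $E$ with degree $q$, and Lemma 5.1 applies.

The reduction of $g/A$ has a simple zero at $1$. Hence the rest of $g^{-1}(E)$ is a disc $B_1$ of radius $e^{-L}$, mapped onto $E$ with degree one.

Since $v(p)>2L$, a point of depth $t\le2L$ has a unique preimage under $z\mapsto z^q$, of depth $t/q$. Its preimages under $f$ therefore consist of one point of depth $\varphi_1(t)$ and $m(t)$ points of depth $\varphi_0(t)$, where
$$\varphi_1(t)=\frac tq+L,\qquad \varphi_0(t)=\max\Big(\frac tq+w,\ \frac t{q^2}+\frac Lq\Big),$$
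$$m(t)=\begin{cases}q&t>\theta,\\1&t\le\theta,\end{cases}\qquad\theta=\frac{q(L-qw)}{q-1}.$$

Let $T=qL/(q-1)\le2L$ be the fixed point of $\varphi_1$. Since $\varphi_0(t)\le(t+L)/q<\varphi_1(t)$, both maps preserve $[0,T]$. So all iterated preimages of $\zeta$ have depth at most $T$. Closed hyperbolic balls are closed in $\mathsf P$, so (S4) shows that $J$ has finite diameter.

Now allow all $w\in[0,L/q]$ and $t\ge0$ in these formulas. Define
$$M_0(t)=1,\qquad M_{n+1}(t)=M_n(\varphi_1(t))+m(t)M_n(\varphi_0(t)).$$
For $0<w<L/q$, we have $N_n(\zeta)=M_n(0)$.

Each $M_n$ is nondecreasing in $t$. Hence the sequence $M_n(0)$ is supermultiplicative, and $M_n(T)$ is submultiplicative.

Fix $T'>T$ such that $T'':=(T'+L)/q<T$. Fix $k$ with $\varphi_1^k(0)\ge T''$. Splitting the recursion at its first use of $\varphi_0$ gives
$$M_n(T')\le1+q\sum_{j<n}M_j(T'')\le1+qn\,M_{n+k}(0).$$
So the growth rates at $0$, $T$ and $T'$ coincide:
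$$\lambda(w):=\sup_{n\ge1}M_n(0)^{1/n}=\inf_{n\ge1}M_n(T)^{1/n}=\lim_{n\to\infty}M_n(T')^{1/n}.\tag{5.1}$$

**Continuity of $\lambda$.** Fix $n$ and $w_0$, and indicate the parameter by a superscript. For $w$ close to $w_0$,
$$M_n^w(0)\ge M_n^{w_0}(0),\qquad M_n^w(T)\le M_n^{w_0}(T').$$
The first inequality holds because the finitely many strict inequalities $t>\theta$ involved persist under perturbation. For the second, note that the $\varphi_i$ are strictly increasing. If a composition of them sends $T'$ to a value $\le\theta$ at $w_0$, it sends $T$ to a value $<\theta$, and this also persists.

By (5.1), these inequalities give lower and upper semicontinuity of $\lambda$, respectively.

For $w=0$ we have $\theta=T$, so $\lambda(0)=2$. For $w=L/q$ we have $\theta=0$, so $\lambda(L/q)=q+1$. By the intermediate value theorem and Theorem 2, every number in $(\log2,\log(q+1))$ is the entropy of some $f$ in the family. Here $q$ can be arbitrarily large.

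It remains to realize $0$ and $\log2$. The map $z^2$ has entropy $0$. For $(Az(z-1))^q$, every point of depth $t\le T$ has exactly two preimages, both of depth $t/q+L\le T$. Its entropy is $\log2$, and its Julia set has finite diameter. ∎

## 6. Proof of Theorem 4

The implications (1)⇒(2)⇒(3) are clear. Once (3)⇒(1) is proved, the density statement follows from Bézivin's theorem quoted in the introduction.

Assume from now on that **$f$ has no repelling classical periodic point**.

### Local estimates

Extend depth to $\mathsf P$ by $t(x)=d_{\mathbb H}(\zeta,x)$, with $t=\infty$ on classical points. The sets $\{t\le R\}$ are closed. Let $(y|w)$ be the depth of the last common point of $[\zeta,y]$ and $[\zeta,w]$. For $y\in\mathbb H$, this is a continuous function of $w\in\mathsf P$, bounded by $t(y)$.

The spherical derivative
$$\|f'\|(x)=|f'(x)|\,\frac{\max(1,|x|)^2}{\max(1,|f(x)|)^2}$$
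extends continuously to $\mathsf P$ and satisfies the chain rule. Depth and the spherical derivative are unaffected by changes of coordinates in $\mathrm{PGL}_2(\mathcal O_K)$, where $\mathcal O_K$ is the valuation ring.

For every rational function $g$ and every $x\in\mathbb H$,
$$\log\|g'\|(x)\le t(x).\tag{6.1}$$
To see this, assume $|x|\le1$ and write $g=P/Q$. Then $\|g'\|=|P'Q-PQ'|/\max(|P|,|Q|)^2$ at $x$. Apply Cauchy's estimate $|P'(x)|\le e^{t(x)}|P(x)|$ to both $P$ and $Q$.

The map $f$ is Lipschitz for the spherical distance. So there is $C>0$ with the following property. For each classical $c$, after normalizing $c=f(c)=0$ by $\mathrm{PGL}_2(\mathcal O_K)$ in source and target,
$$f(z)=\sum_{j\ge1}f_jz^j\quad\text{on }|z|<e^{-C},\qquad |f_j|\le e^{Cj},\qquad |f_1|=\|f'\|(c).$$
This has two consequences.

**(L1)** If $r<e^{-2C}\|f'\|(c)$, then $f$ maps the closed spherical ball $B(c,r)$ onto $B(f(c),r\|f'\|(c))$, multiplying distances by $\|f'\|(c)$. Indeed, the linear term strictly dominates on this ball.

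**(L2)** Let $x$ be of type II or III. Then $t(fx)\ge t(x)-C$. Moreover,
$$t(fx)\ge t(x)-\log\|f'\|(x)\qquad\text{or}\qquad t(fx)\ge2t(x)-2C.$$
We call $x$ *regular* if the first alternative holds.

Statement (L2) is trivial when $t(x)\le C$. Otherwise, normalize so that $x$ corresponds to the disc $|z|\le r=e^{-t(x)}$. Then $e^{-t(fx)}=\max_j|f_j|r^j\le e^Cr$. If $j=1$ attains the maximum, then $x$ is regular, because $|f_1|\le\|f'\|(x)$. If not, the maximum is at most $(e^Cr)^2$.

### Derivatives grow subexponentially

**Lemma 6.1.** *Put $a_n=\max_{\mathsf P}\log\|(f^n)'\|$. Then $\limsup a_n/n\le0$.*

*Proof.* Suppose not. The functional $\chi(\nu)=\int\log\|f'\|\,d\nu$ is affine and upper semicontinuous on Radon probability measures on $\mathsf P$. A cluster point of the empirical measures of suitable orbit segments realizing $a_n$ is invariant and has $\chi>0$. The maximum of $\chi$ over invariant measures is attained at an extreme point. So there is an ergodic $\nu$ with $0<\chi(\nu)<\infty$.

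Birkhoff's theorem and (6.1), applied to $g=f^n$, give $\nu(\mathbb H)=0$. By inner regularity, $\nu$ is carried by a $\sigma$-compact, hence separable, subset of $\mathbb P^1(K)$.

Apply the Birkhoff and Poincaré recurrence theorems in the natural extension. We obtain a classical backward orbit $(z_{-n})_{n\ge0}$ that returns arbitrarily close to $z_0$ at arbitrarily large times, and for which
$$\Delta_n:=\|(f^n)'\|(z_{-n})=e^{n\chi(\nu)+o(n)}.$$

The positive numbers $\Delta_n^2/\Delta_{n-1}$ tend to infinity. So we can choose $r>0$ with
$$r/\Delta_n<e^{-2C}\Delta_n/\Delta_{n-1}=e^{-2C}\|f'\|(z_{-n})\qquad(n\ge1).$$
By (L1), $f^n$ maps $B(z_{-n},r/\Delta_n)$ onto $B(z_0,r)$, multiplying distances by $\Delta_n$.

Choose $n$ with $\Delta_n>1$ and $z_{-n}\in B(z_0,r)$. The inverse branch is then a contraction of $B(z_0,r)$ into itself. Its fixed point is a repelling classical periodic point, a contradiction. ∎

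### A potential that controls the derivative

**Lemma 6.2.** *There is a positive Radon measure $\sigma$ of mass $2$ on $\mathsf P$ such that $u(y)=-\int(y|w)\,d\sigma(w)$ satisfies*
$$u(fx)\ge u(x)+\log\|f'\|(x)\qquad(x\in\mathbb H).$$

*Proof.* If $f'\equiv0$, take $\sigma=2\delta_\zeta$. Assume now that $f'\not\equiv0$.

Let $\mathcal U$ be the set of functions on $\mathbb H$ of the form $\text{const}-\int(\cdot|w)\,d\sigma(w)$, with $\sigma$ positive of mass $2$. Consider the functions
$$\tfrac1j\log|P(y)|-2\log^+|y|,\qquad 0\ne P\in K[z],\quad \deg P\le2j.\tag{6.2}$$
Each belongs to $\mathcal U$. Its measure is $1/j$ times the divisor of zeros of $P$, completed to degree $2j$ by a mass at $\infty$.

Finite maxima of these functions also belong to $\mathcal U$. Indeed, such a maximum is piecewise affine on a finite tree containing $\zeta$, and locally constant off that tree. For a function of this kind, $\sigma$ is its Laplacian plus $2\delta_\zeta$. Positivity of $\sigma$ means that the function is bounded above, and that its outgoing slopes sum to at least $-2$ at $\zeta$ and to at least $0$ elsewhere in $\mathbb H$. These conditions are preserved by maxima.

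For $n\ge0$ and $y\in\mathbb H$, put
$$u_n(y)=\max_{f^n(x)=y}\log\|(f^n)'\|(x).$$
We claim that $u_n$ is a finite maximum of functions (6.2).

Let $g=f^n$, and let $\psi$ be either $g'$ or $z^2g'$. Write the characteristic polynomial of $\psi$ for the extension $K(z)/K(g)$ as
$$X^{d^n}+\sum_{j\ge1}P_j(g)X^{d^n-j},$$
with $P_j$ rational functions. The points of $g^{-1}(y)$ are the extensions of the absolute value $y$ from $K(g)$ to $K(z)$. The Newton polygon therefore gives
$$\max_{g(x)=y}|\psi(x)|=\max_j|P_j(y)|^{1/j}.$$
Since $\|g'\|$ is bounded, $|P_j(y)|\le\text{const}\cdot\max(1,|y|)^{2j}$ on $\mathbb H$. Hence $P_j$ is a polynomial of degree at most $2j$. Taking the maximum over both choices of $\psi$ proves the claim.

For $\varepsilon>0$, put
$$U_\varepsilon=\sup_{n\ge0}(u_n-n\varepsilon).$$
We have $u_0=0$ and $u_n\le a_n$. By Lemma 6.1, this supremum is a maximum over finitely many $n$, so $U_\varepsilon\in\mathcal U$.

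The chain rule gives $u_{n+1}(fx)\ge u_n(x)+\log\|f'\|(x)$. Therefore
$$U_\varepsilon(fx)\ge U_\varepsilon(x)+\log\|f'\|(x)-\varepsilon.$$
Let $\varepsilon\to0$ along a subnet on which the associated measures converge weakly to some $\sigma$. Then $U_\varepsilon-U_\varepsilon(\zeta)$ converges pointwise on $\mathbb H$ to the required function $u$. ∎

### Bounding the depth

We may assume that $J$ has more than one point. Fix a separating point $a$, and let $X$ be the closure of its backward orbit. By (S4), $J\subset X$. It therefore suffices to bound $t$ on that backward orbit.

Every classical point of $X$ lies in $J$. Indeed, a classical point outside $J$ has a disc neighbourhood disjoint from $J$. Such a disc contains no separating point, whereas all iterated preimages of $a$ are separating by Lemma 2.2.

Take $\sigma$ and $u$ from Lemma 6.2. For $R>0$, let $V_R$ be the union of the components of $\{t>R\}$ that have $\sigma$-mass at least $1/4$. There are at most eight such components, and $\overline{V_{R+1}}\subset V_R$. Hence $Z=\bigcap_R\overline{V_R}$ consists of at most eight points, all classical.

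No $x\in X$ has all of $x,fx,\dots,f^8x$ in $Z$. Otherwise two of these points would coincide. That would give a classical periodic point in $J$, which must be repelling.

By compactness, we can therefore fix $R$ such that $V=V_R$ satisfies
$$\text{for every }x\in X,\text{ one of }x,fx,\dots,f^8x\text{ lies outside }V.\tag{6.3}$$

If $y\in\mathbb H\setminus V$, then $(y|w)\le R$ except on a set of $w$ of $\sigma$-mass less than $1/4$. So $-u(y)\le2R+t(y)/4$. The function $\tau=t+u$ thus satisfies
$$\tau\le t\ \text{ on }\mathbb H,\qquad \tau\ge\tfrac34t-2R\ \text{ on }\mathbb H\setminus V.\tag{6.4}$$
By Lemma 6.2, it also satisfies
$$\tau(fx)\ge\tau(x)\quad\text{whenever $x$ is regular}.\tag{6.5}$$

Fix a constant
$$M>\max\big(27C+4R,\ t(a)+8C\big).$$
Let $x\in f^{-n}(a)$, and write $x_i=f^i(x)$ for $0\le i\le n$. If $n<8$, then $t(x)\le t(a)+8C$ by (L2). So assume $n\ge8$, and put
$$I=\{i\in\{0,\dots,n\}:x_i\notin V\}.$$
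By (6.3), $I$ meets every block of nine consecutive indices.

**Claim.** If $i<j$ are consecutive elements of $I$ and $\tau(x_i)\ge M$, then $\tau(x_j)\ge\tau(x_i)$.

If $x_i,\dots,x_{j-1}$ are all regular, this follows from (6.5). Otherwise the second alternative of (L2) holds at one of these steps. Since $j-i\le9$, we get
$$t(x_j)\ge2t(x_i)-18C.$$
Using (6.4) and $t(x_i)\ge\tau(x_i)\ge M$, we obtain
$$\tau(x_j)\ge\tfrac32t(x_i)-\tfrac{27}2C-2R\ge t(x_i)\ge\tau(x_i).$$
This proves the claim.

Let $i_0$ and $i_1$ be the first and last elements of $I$. Since $n-i_1\le8$,
$$\tau(x_{i_1})\le t(x_{i_1})\le t(a)+8C<M.$$
The claim then forces $\tau(x_{i_0})<M$. Since $i_0\le8$, (6.4) and (L2) give
$$t(x)\le\tfrac43(M+2R)+8C.$$
This bound is independent of $n$ and $x$. Hence $X$, and with it $J$, lies in a closed hyperbolic ball. ∎
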